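# Deterministic gossiping in directed radio networks in $n^{8/7+o(1)}$ rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In gossiping, each node of a strongly connected radio network of unknown topology must learn the rumor of every other node. Since 2004 the best deterministic bound has been $\tilde O(n^{4/3})$ rounds. We give a deterministic protocol that takes $n^{8/7}2^{O(\sqrt{\log n})}$ rounds. For maximum in-degree $\Delta$ we also obtain $\Delta^{1/2}n^{1+o(1)}$. The method adapts the approach of Song and Fragouli to pliable index coding: accept any sufficiently large set of new messages, and group the senders dyadically by effective degree.

## 1. Introduction

### Model

We use the standard ad-hoc radio network model [1, 10]. The network is a strongly connected digraph $G=(V,E)$ on $n$ nodes. Nodes have distinct labels from a known range of size $O(n)$ and do not know the topology. They start together and work in synchronous rounds.

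In each round a node either transmits or listens. A listening node receives a message if exactly one of its in-neighbors transmits. Otherwise it receives nothing and cannot detect a collision. Message size and local computation are unrestricted. Each node starts with a rumor, and *gossiping* is complete when every node knows every rumor.

### Previous results

Chrobak, Gąsieniec and Rytter [3] gave a deterministic $\tilde O(n^{3/2})$ protocol. Gąsieniec, Radzik and Xin [7] improved this to $\tilde O(n^{4/3})$ in 2004. For general digraphs, only the logarithmic factors have improved since [8]. The best lower bound is $\Omega(n\log n)$ [4], and randomized protocols take $\tilde O(n)$ rounds [5].

In 2026, Wu and Chrobak [10] obtained $\tilde O((mn)^{3/5})$ for digraphs with $m$ edges. They also obtained $\tilde O(\Delta^{1/2}n)$ when all in-degrees and out-degrees equal $\Delta$. When only in-degrees are bounded by $\Delta$, the corresponding bound is $\tilde O(\Delta n)$ [7]. They describe "closing or reducing" the gap between $n^{4/3}$ and $n$ as a major open problem.

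### New results

**Theorem 1.** There is a deterministic protocol that completes gossiping on every strongly connected digraph in $n^{8/7}\,2^{O(\sqrt{\log n})}$ rounds.

**Theorem 2.** There is a deterministic protocol that completes gossiping in $\Delta^{1/2}n\,2^{O(\sqrt{\log n})}$ rounds, where $\Delta$ is the maximum in-degree.

Theorem 1 shows that the exponent $4/3$ is not optimal. It also beats $(mn)^{3/5}$ at every density, since $m\ge n$. Theorem 2 removes the regularity assumption of [10] at the cost of an $n^{o(1)}$ factor.

We do not close the gap: whether $n^{1+o(1)}$ rounds suffice remains open. Our proofs need a label range of size $O(n)$, as in the model of [10], whereas [7] also allows polynomially large labels.

### Method and credit

In pliable index coding, a client is satisfied by *any* $t$ messages that it lacks. Song and Fragouli [9] exploit this deterministically. They measure a message by its *effective degree*, which counts only the clients not yet covered, and treat messages in the same dyadic range together. We use these ideas in two places, though we need none of their theorems.

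- **Building a schedule (Section 3).** A node is satisfied by any $k$ rumors. In about $k$ rounds, either some node is satisfied, or the nodes find a short communication schedule, which we call a *plan*.
- **Reducing congestion (Sections 5 and 6).** For many parts of the plan at once, we group nodes dyadically by the number of undelivered rumors they hold and serve any member of the top group.

We then execute the plan with short selectors that may fail on a few senders. A round robin identifies the failures. Only those are sent again, and each attempt halves their number.

Several ingredients come from earlier radio protocols. Broadcasting from a node that holds many rumors is from [3]. Replays, and alternating this broadcasting with path doubling, are from [7]. Handling strong components in topological order appears in [2]. The contention step in Lemma 7 is the TripleSel protocol of [10], with its strong selector on packets replaced by an arbitrary family.

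## 2. Tools

### Conventions

From now on $n$ is a power of two bounding the label range, and $V\subseteq[n]=\{0,\dots,n-1\}$. Put
$$\lambda=\log_2 n,\qquad Q=2^{\lceil\sqrt\lambda\,\rceil}.$$
The notation $O^*(\cdot)$ hides a factor $Q^{O(1)}$, which absorbs powers of $\lambda$.

Every subroutine has a length known to all nodes. Nodes that do not take part stay silent. In a *round robin* the labels transmit one at a time, which takes $n$ rounds.

Every message contains its sender's label, rumor and full history. A *run* is an interval of rounds. A *chain* is a sequence of successful transmissions $y_0\to y_1\to\dots\to y_t$ in increasing rounds. Node $x$ *hears* $y$ in a run if $x=y$ or the run contains a chain from $y$ to $x$. In that case $x$ knows the chain and everything that $y$ knew when the run began.

To *replay* a run, nodes transmit in the same relative rounds as before, with their current histories. If only some nodes take part, every previously successful transmission between two of them succeeds again.

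In an induced subgraph $G[P]$, an *ancestor* of $x$ is a node with a path to $x$, including $x$ itself. A set is *closed* if it contains all ancestors of its members. A *source component* is a closed strong component.

### Selectors

A family of subsets of $[n]$ *isolates $y$ from $X$* if some member meets $X$ in exactly $\{y\}$. Nodes *run* the family by transmitting in round $i$ if their label lies in the $i$th set. Suppose $X$ contains $z$ and all in-neighbors of $z$ that run the family. Then $z$ receives from each such in-neighbor that is isolated from $X$.

**Lemma 3** (see [6]).

(a) For $1\le a\le d$ there is a family of $O(d^2\lambda/a)$ sets, called a *$(d,a)$-selector*, such that whenever $|X|\le d$, fewer than $a$ elements of $X$ are not isolated from $X$.

(b) For integers $d,r\ge1$ there is a family of $O(dr\lambda)$ sets, called a *$(d,r)$-sifter*, such that whenever $|X|\le d$ and $z\in[n]$, at most $|X|/r$ elements of $X$ are not isolated from $X\cup\{z\}$.

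*Proof.* (a) Put each label in each set independently with probability $1/(2d)$. Fix $X$ and an $a$-element subset $Y$ of $X$. One random set isolates some element of $Y$ from $X$ with probability at least $a/(4d)$. There are at most $(2n+1)^d$ pairs $(X,Y)$, so a union bound gives the claim.

(b) Combine the $(2b,\lceil b/r\rceil)$-selectors for all powers of two $b\le d$. For nonempty $X$, use the one with $b\le|X|<2b$. ∎

A *$d$-sifter* means a $(d,2)$-sifter. All these families are fixed in advance.

### Pliable broadcast

Let $s\le n^{O(1)}$ be a power of two. The subroutine $\mathrm{Cast}(s)$ is run by a set $P$ in which some nodes, the *sources*, hold packets. A node is *informed* once it holds the packet of any source. Sources keep their own packets, and other nodes keep the first one they receive.

The subroutine has ticks $t=1,\dots,4s$. Let $\sigma(x)$ be the tick in which $x$ is informed, with $\sigma=0$ for sources. In tick $t$, for each power of two $a$ dividing $t$, the nodes with $\sigma\in[t-a,t)$ run an $a$-sifter. After the last tick, the whole run is replayed once. The total length is $O(s\lambda^2)$.

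A cast is *complete* if it informs every node that has a source among its ancestors in $G[P]$.

**Lemma 4.** If $G[P]$ has in-degrees at most $4s$, and every node of $P$ hears fewer than $s$ nodes during $\mathrm{Cast}(s)$, then the cast is complete.

*Proof.* Suppose $x$ is informed by $z$. For a dyadic interval $J\subseteq[0,4s)$, let $c(J)$ count the in-neighbors of $x$ with $\sigma\in J$. Take the smallest dyadic $J$ containing $\sigma(z)$ with $c(J)\le|J|$. It exists by the degree bound.

We have $c(J)>|J|/2$. This is clear if $|J|=1$, and otherwise follows from minimality. In the tick just after $J$, node $x$ therefore receives from more than $|J|/4$ nodes with $\sigma\in J$. In particular, $J\supseteq[\sigma(z),\sigma(x))$.

Apply this to every edge of the chain that informed $x$. The resulting dyadic intervals cover $[0,\sigma(x))$, and the maximal ones are disjoint. The replay carries everything received along this chain to $x$. So $x$ hears more than $\sigma(x)/4$ nodes, which forces $\sigma(x)<4s$.

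If the cast were incomplete, some uninformed node would have an in-neighbor with $\sigma<4s$. The sifter for $[0,4s)$ would inform it, a contradiction. ∎

A *broadcast* is $\mathrm{Cast}(2n)$ run by all nodes. It is always complete and takes $O^*(n)$ rounds.

**Electing leaders.** With $O(\lambda)$ complete casts, $P$ can choose exactly one leader in each source component of $G[P]$, and none elsewhere.

All nodes start as candidates. For each label bit in turn, the candidates with bit 1 are sources, and informed candidates with bit 0 withdraw. Exactly one candidate survives in each source component.

Next, for each bit position and value, the survivors with that value are sources. A survivor becomes a leader unless it is informed in a cast for a value opposite to its own. Thus it becomes a leader exactly when no other survivor is its ancestor, that is, when it lies in a source component.

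### Settling nodes

The protocol begins by electing a leader of $G$, the *root*. All nodes maintain a common set of *settled* nodes, initially just the root. They also maintain a tree of edges of $G$ that spans this set and is directed toward the root. The other nodes are *active* and form the set $A$.

The subroutine $\mathrm{Sync}$ takes $O^*(n)$ rounds:

1. Run a round robin.
2. The settled nodes transmit one at a time, in order of decreasing depth in the tree.
3. The root broadcasts its history. The new settled set consists of all nodes heard by the root in that history.

Every node on a chain to the root is itself heard by the root. So the history contains a suitable new tree, which all nodes choose by a fixed rule. By construction:

> **(S)** If $y$ has been heard by a node that is settled or has a settled out-neighbor, then $y$ is settled after the next Sync.

Gossiping is complete once a Sync leaves no active node.

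## 3. Many rumors or a short plan

A *plan* is a sequence of *steps*. Step $e$ has a type and an integer weight $d_e\ge1$, both known to all nodes. It also has a set $V_e$ of *participants*, and each node knows whether it belongs to $V_e$. There are two types.

- In an **open step**, each participant has at most $d_e$ in-neighbors in $V_e$. The step *permits* each edge of $G[V_e]$.
- A **recorded step** refers to an earlier run of $d_e$ rounds. It permits each chain of that run whose nodes all lie in $V_e$.

Every step also permits staying at any node. A plan *links* $v$ to $x$ if some walk from $v$ to $x$ consists of one permitted walk from each step, in order.

The *weight* of a plan is $\sum_e d_e$. Its *load* is the maximum number of steps in which one node participates. Its *restriction* to a set $Y$ replaces each $V_e$ by $V_e\cap Y$.

Put $s_j=Q^j$. We define a subroutine $\mathrm{Probe}_j(P)$, run by a set $P$. $\mathrm{Probe}_0$ does nothing. For $j\ge1$, start with $W=P$ and $D=\emptyset$, and call the nodes of $W\setminus D$ *live*. For $i=1,\dots,Q$, do the following.

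1. The live nodes run a $2s_j$-sifter and then $\mathrm{Probe}_{j-1}(W\setminus D)$. Let $H_y$ be the set of nodes that a live node $y$ hears during these two operations. Call $y$ *heavy* if $|H_y|\ge s_{j-1}$.
2. $W$ runs $\mathrm{Cast}(s_j)$. Each heavy $y$ is a source, with packet $H_y$. The uninformed nodes form the *batch* $X_i$ and leave $W$.
3. $W$ elects leaders, using $\mathrm{Cast}(s_j)$.
4. $W$ runs $\mathrm{Cast}(s_j)$. Each leader is a source, with the packet it held after item 2. A node that finds its own label in its new packet joins $D$.

All decisions use only events inside the subroutine. Hence the nodes of a closed set $Y\subseteq P$ behave exactly as in $\mathrm{Probe}_j(Y)$.

**Lemma 5.** Let $j\le\sqrt\lambda+1$. Then $\mathrm{Probe}_j$ takes $O^*(s_j)$ rounds. Suppose $G[P]$ has in-degrees at most $2s_j$, and every node of $P$ hears fewer than $s_j$ nodes during $\mathrm{Probe}_j(P)$. Then the nodes obtain a plan with participants in $P$, weight $O^*(s_j)$ and load $O^*(1)$. It links $v$ to $x$ whenever $G[P]$ has a path from $v$ to $x$.

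*Proof.* We use induction on $j$. The types and weights of the steps will depend only on $j$ and $n$. For $j=0$ the hypothesis forces $P=\emptyset$, since every node hears itself, and we take the empty plan.

Let $j\ge1$. By Lemma 4, the casts in items 2–4 are complete. So $X_i$ is closed in $G[W]$ when it leaves. Consequently no edge goes from a later batch to an earlier one, and $W$ is always a union of strong components of $G[P]$.

*The set $D$.* Consider a source component $C$ of $G[W]$ in item 4 of iteration $i$. Its leader's packet lists at least $s_{j-1}$ nodes. At the start of the iteration these nodes were live and were ancestors of the leader. They therefore lie in $C\cup X_i$.

Every node of $C$ gets this packet, and so has heard all the listed nodes. The listed nodes of $C$ join $D$. Nodes outside source components are listed in no leader's packet. We conclude:

> $(*)$ A node joins $D$ only while its strong component is a source component of $G[W]$. Every node of that component hears it during the run.

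*The batches partition $P$.* A node that stays in $W$ during iteration $i$ holds some leader's packet after item 4. So it hears at least $s_{j-1}$ nodes that were live at the start of this iteration and are not live at its end. These sets are disjoint for different $i$. A node that stayed for all $Q$ iterations would hear at least $Qs_{j-1}=s_j$ nodes, contrary to the hypothesis.

*The plan.* In item 1 of iteration $i$, the set $X_i\setminus D$ is closed among the live nodes and contains no heavy node. By the sifter, its nodes have fewer than $2s_{j-1}$ live in-neighbors each. The induction hypothesis therefore gives a plan $\Pi_i$ for $X_i\setminus D$.

Let $\mathsf O$ be the open step with participants $P$ and weight $2s_j$. Let $\mathsf{Rec}$ be the recorded step with participants $P$ that refers to the whole run of $\mathrm{Probe}_j(P)$. Our plan is the concatenation, for $i=1,\dots,Q$, of
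$$\mathsf O,\ \Pi_i,\ \mathsf O,\ \mathsf{Rec},\ \mathsf O,\ \Pi_i .$$

A path in $G[P]$ visits the batches in increasing order. The first $\mathsf O$ permits the edge entering $X_i$. If the part of the path in $X_i$ avoids $D$, then $\Pi_i$ links its ends.

Otherwise, let $u$ and $u'$ be the first and last nodes of $D$ on this part. The component of $u'$ was a source component at a time when $W$ contained $X_i$. So $u$ lies in that component, and by $(*)$, $\mathsf{Rec}$ links $u$ to $u'$. The steps $\Pi_i,\mathsf O$ cover the portion before $u$, and $\mathsf O,\Pi_i$ cover the portion after $u'$.

*Costs.* Let $T_j$, $w_j$ and $\mu_j$ be the running time, weight and load. They vanish for $j=0$. Each node participates in at most one of the plans $\Pi_i$, so
$$T_j=Q\bigl(T_{j-1}+O(s_j\lambda^3)\bigr),\qquad w_j=Q(2w_{j-1}+6s_j+T_j),\qquad \mu_j\le4Q+2\mu_{j-1}.$$
Thus $T_j/s_j=O(jQ\lambda^3)$, $\ w_j/s_j=O(2^jjQ^2\lambda^3)$ and $\mu_j=O(2^jQ)$. All three are $O^*(1)$, because $2^j\le2Q$. ∎

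## 4. Phase I and the proof of Theorem 2

**Lemma 6 (Phase I).** Let $1\le R\le n$. In $O^*(Rn)$ rounds the nodes obtain a plan $\Pi$ of weight $L=O^*(n/R)$ and load $\mu=O^*(1)$ for which the following holds from then on.

> **(E)** The restriction of $\Pi$ to the current active set links every active node to an active node that has a settled out-neighbor.

*Proof.* Let $h$ be the least integer with $Q^h\ge n/R$, and put $k=Q^h$. Then $h\le\sqrt\lambda+1$ and $k\le Qn/R$.

Repeat the following. The active nodes run a round robin and then $\mathrm{Probe}_h(A)$. Those that hear at least $k$ nodes in these two operations are the sources of a broadcast. All nodes thereby learn whether a source exists. If one does, run Sync and repeat. Otherwise stop.

Each repetition takes $O^*(n)$ rounds. Each one except the last settles at least $k$ nodes, so there are at most $R+1$. In the last one, all in-degrees of $G[A]$ are below $k$, and Lemma 5 gives $\Pi$.

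Let $A_0$ be the active set at that time. The graph $G$ is strongly connected and the root is settled. So every $v\in A_0$ has a path in $G[A_0]$ to a node with an out-neighbor outside $A_0$, and $\Pi$ links $v$ to that node. For a later active set containing $v$, cut the linking walk just before its first settled node, if it has one. Prefixes of permitted walks are permitted, so (E) follows. ∎

**Proof of Theorem 2.** The nodes find $\Delta$ using a round robin and a binary search with $O(\lambda)$ broadcasts. Run Phase I with $R=\lceil\sqrt\Delta\,\rceil$, and then go through $\Pi$ in order.

In a recorded step, the participants replay the run. In an open step $e$, they run a $(\min(d_e,\Delta)+1,\,1)$-selector, which takes $O(d_e\Delta\lambda)$ rounds. Every node then hears all nodes linked to it. By (E) and (S), one Sync completes gossiping. The total time is $O^*(Rn+L\Delta)=O^*(\Delta^{1/2}n)$. ∎

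## 5. Using the plan

From now on $R=\lceil n^{1/7}\rceil$ and $\Pi$ is the plan from Phase I. Thus
$$n\le R^7,\qquad L=O^*(R^6),\qquad \sum_e|V_e|\le\mu n=O^*(R^7). \tag{1}$$
The sets $V_e$ stay fixed, but we always use the restriction of $\Pi$ to the current $A$. So "participant" now means active participant.

A *segment* $I$ is a sequence $e_1,\dots,e_q$ of consecutive steps, and $w(I)$ is its weight. For active $x$, let $\mathrm{In}_I(x)$ be the set of nodes that $I$ links to $x$. This set contains $x$, and it can only shrink as $A$ shrinks.

A *position* of $I$ is a pair $(x,p)$ with $x\in A$ and $0\le p\le q$. There is an *arc* $(y,p-1)\to(x,p)$ if $e_p$ permits a walk from $y$ to $x$. The arc is *open* if $e_p$ is open and $y\ne x$.

### Sweeps

A sweep moves abstract *names* through a segment. Beforehand, each active node *seeds* any names it wishes at its own positions. During the sweep, $x$ computes sets $N(x,p)$ of names, with $N(x,p)$ containing the seeds at $(x,p)$. An arc *drops* a name if the name belongs to the set at its tail but not to the set at its head.

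**Lemma 7.** Let $\mathcal F$ be a commonly known family of $M\ge1$ sets of names. There is a sweep of $I$ in $O(w(I)\sqrt M\,\lambda)$ rounds with these properties.

(a) Each name in $N(x,p)$ is seeded at some position $(y,p')$ from which $(x,p)$ is reachable and for which $x$ hears $y$ during the sweep.

(b) Only open arcs drop names.

(c) Let $\Gamma$ be a set of positions closed under predecessors, and let $U$ be the set of names seeded in $\Gamma$. If $\mathcal F$ isolates $\alpha$ from $U$, then no arc inside $\Gamma$ drops $\alpha$.

*Proof.* Process the steps in order. In step $e_p$, each node $x$ starts from $N(x,p-1)$ and adds its seeds for $(x,p)$ at the end. Nonparticipants add nothing else.

In a recorded step, the participants replay the run. At every reception that also occurred in the original run, the receiver adds the sender's current set to its own.

In an open step of weight $d$, put $a=\lceil d/\sqrt M\,\rceil$. A transmitting participant $y$ sends $N(y,p-1)$, and participants add every set that they receive. The transmissions are:

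1. All participants run a $(d+1,a)$-selector.
2. If $a>1$, then for each $F\in\mathcal F$ in turn, the participants $y$ with $N(y,p-1)\cap F\ne\emptyset$ run an $a$-sifter.

When $a>1$ we have $a\le2d/\sqrt M$. So both parts take $O(d\sqrt M\lambda)$ rounds. Properties (a) and (b) hold by construction.

For (c), take an open arc into $(x,p)\in\Gamma$ whose tail holds $\alpha$. Let $Y\ne\emptyset$ be the set of participating in-neighbors $y$ of $x$ with $\alpha\in N(y,p-1)$. If $|Y|\ge a$, then $x$ receives from a member of $Y$ in part 1.

Otherwise $a>1$. Choose $F$ with $F\cap U=\{\alpha\}$. By (a), every participating in-neighbor $y$ of $x$ has $N(y,p-1)\subseteq U$. So the in-neighbors that run the sifter for $F$ are exactly those in $Y$, and $x$ receives from one of them. ∎

### Serving by effective degree

Suppose each active node $x$ has a set $K(x)$ of nodes that it has heard since Phase I ended. Let $S$ be the union of the sets $V_e$ over a commonly known set of steps. The *effective degree* of $x$ for $S$ is
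$$|K(x)\cap S\cap A|.$$
Node $x$ can compute it, because histories reveal participation. Let $g(S)$ be the largest power of two not exceeding the maximum effective degree of an active node. Put $g(S)=0$ if no active node has positive effective degree.

**Lemma 8 (survey).** Given $m$ such sets $S$, in $O^*(n+L\sqrt m)$ rounds all nodes learn all the values $g(S)$, and at least $g(S)$ active nodes of each $S$ become settled. Here $g$ refers to the start of the survey.

*Proof.* The names are the pairs $(S,c)$ with $0\le c\le\lambda$, where $S$ is represented by its index. Node $x$ seeds $(S,c)$ at $(x,0)$ if its effective degree for $S$ is at least $2^c$. Sweep the whole plan, with $\mathcal F$ the family of all singletons. Then run Sync.

By Lemma 7(c), no name is dropped. By (E), every seeded name reaches a node with a settled out-neighbor. The root therefore learns exactly which names were seeded, and its broadcast determines all the values $g(S)$.

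By Lemma 7(a), a node holding $(S,c)$ has heard some node that seeded this name. That node had heard at least $2^c$ active nodes of $S$. By (S), these become settled. ∎

### Executing segments

Call a step *wide* if it is open and its weight exceeds $R^2$. By (1), there are $O^*(R^4)$ wide steps. To *execute* a segment $I$ means to make every active $x$ hear every node of $\mathrm{In}_I(x)$.

**Lemma 9.** Let $\mathcal I$ be a collection of disjoint segments. Suppose all nodes know integers $\kappa_I\ge1$ and $\omega_e\ge0$ such that, for all active $x$, all $I\in\mathcal I$ and all wide $e\in I$,
$$|\mathrm{In}_I(x)|\le\kappa_I,\qquad |\mathrm{In}_I(x)\cap V_e|\le\omega_e. \tag{2}$$
Then all segments in $\mathcal I$ can be executed in one run, which leaves $A$ unchanged and has length
$$O^*\Bigl(n+R\sum_e\omega_e+\sum_{I\in\mathcal I}w(I)\bigl(R^2+\sqrt{\kappa_I/R}\,\bigr)\Bigr). \tag{3}$$
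The first sum is over the wide steps of these segments.

*Proof.* We describe the protocol for one segment $I$. With several segments, each pass or sweep is performed for all of them in turn, and they share the round robin that follows.

*First pass.* Go through $I$ in order. In a recorded step, the participants replay the run. In an open step $e$ that is not wide, they run a $(d_e+1,1)$-selector. In a wide step $e$, they run an $(\omega_e,R)$-sifter. If $\omega_e=0$, that step has no participants and is skipped.

Call an open arc $(y,p-1)\to(z,p)$ *missed* if $z$ does not receive from $y$ in step $e_p$. Only wide steps have missed arcs.

Now run a round robin. Each $z$ learns its participating in-neighbors for every step, and so identifies its missed arcs. For each missed arc $(y,p-1)\to(z,p)$, it seeds the label $y$ as a name at $(z,p)$. These are the seeds of generation 1.

*Repairs.* Put $\nu=\lceil\mu\kappa_I/R\rceil$, and let $\mathcal F$ be a $\nu$-sifter. For $t=1,\dots,\lambda+1$:

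1. Perform a new sweep of $I$ with family $\mathcal F$, using only the seeds of generation $t$.
2. Run a round robin, in which every node announces its sets $N(\cdot,p)$ from this sweep.
3. Whenever an open arc into $(z,p)$ dropped a name, $z$ seeds that name at $(z,p)$ for generation $t+1$.

Since $|\mathcal F|=O(\nu\lambda)$, the total length is (3). By Lemma 7(a) and induction on $t$, a node that seeds or holds the name $y$ has heard the node $y$ since the first pass ended.

*Few names matter to any one node.* Fix an active node $x$. Let $\Gamma$ be the set of positions from which $(x,q)$ is reachable. Let $U_t$ be the set of names seeded in $\Gamma$ in generation $t$.

For a wide step $e=e_p$, let $Y_e$ be the set of participants $y$ with $(y,p-1)\in\Gamma$. Then $Y_e\subseteq\mathrm{In}_I(x)\cap V_e$, so $|Y_e|\le\omega_e$.

Suppose $(y,p-1)\to(z,p)$ is a missed arc inside $\Gamma$. The set $Y_e$ contains $z$ and all its participating in-neighbors. So the sifter did not isolate $y$ from $Y_e$. At most $|Y_e|/R$ nodes have this property. Each node lies in at most $\mu$ sets $V_e$, so
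$$|U_1|\le\sum_e\frac{|Y_e|}{R}\le\frac{\mu\,|\mathrm{In}_I(x)|}{R}\le\nu .$$

*All these names reach $x$.* By Lemma 7, $U_{t+1}$ consists of names in $U_t$ that $\mathcal F$ does not isolate from $U_t$. Hence $|U_{t+1}|\le|U_t|/2$. Since $|U_1|\le n$, we get $U_{\lambda+2}=\emptyset$.

So each $y\in U_1$ lies in $U_t\setminus U_{t+1}$ for some $t\le\lambda+1$. In sweep $t$, this name is seeded in $\Gamma$ and is dropped by no arc inside $\Gamma$. It therefore reaches $(x,q)$, and $x$ hears $y$ after the first pass.

Finally, let $v\in\mathrm{In}_I(x)$, and take a path of arcs from $(v,0)$ to $(x,q)$. If it has no missed arc, then $x$ hears $v$ in the first pass. Otherwise, the node $y$ at the tail of its first missed arc hears $v$ in the first pass. Since $y\in U_1$, node $x$ later hears $y$, and hence $v$. ∎

## 6. Phase II and the proof of Theorem 1

### Blocks

Cut $\Pi$ from left to right into *blocks*. End the current nonempty block whenever the next step would bring its weight above $L/R$. Two consecutive blocks have total weight above $L/R$, so the number of blocks is $B\le2R+1$.

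Call a block *short* if its weight is at most $L/R$. Every other block is a single step. For a block $b$, put $V_b=\bigcup_{e\in b}V_e$. Then $\sum_b|V_b|\le\mu n$.

For $\ell\ge0$, cut each short block into consecutive segments of $2^\ell$ steps, the last possibly shorter. These are the *level-$\ell$ segments*. Each level-$(\ell+1)$ segment consists of one or two level-$\ell$ segments. At level $\ell^*=\lceil\log_2L\rceil=O(\lambda)$, the segments are the short blocks themselves.

### Stages

We run stages $\ell=0,\dots,\ell^*$. Stage $\ell$ produces commonly known integers $\kappa_b$ and $\omega_e$. They satisfy (2) for all level-$\ell$ segments, with $\kappa_I=\kappa_b$ when $I$ lies in block $b$. They also satisfy
$$\sum_e\omega_e=O^*(R^7),\qquad \sum_b\kappa_b=O^*(R^6). \tag{4}$$
Stage $\ell$ has three parts.

**Part 1: execute all level-$\ell$ segments.** For $\ell=0$, run a round robin and replay each recorded step.

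For $\ell>0$, apply Lemma 9 twice in succession to the level-$(\ell-1)$ segments, using the bounds from the previous stage. This suffices. If a concatenation $II'$ links $v$ to $x$ through $y$, then $y$ hears $v$ in the first application and $x$ hears $y$ in the second.

Let $K(x)$ be the set of nodes that $x$ hears in this part. It stays fixed for the rest of the stage, and it contains $\mathrm{In}_I(x)$ for every level-$\ell$ segment $I$.

**Part 2: survey the wide steps.** Apply Lemma 8 once to the sets $V_e$ of the wide steps, and put $\omega_e=2g(V_e)$. This gives the second bound in (2). Since $\omega_e\le2|V_e|$, it also gives the first bound in (4).

**Part 3: survey the blocks $R$ times.** Apply Lemma 8 to the sets $V_b$, $R$ times in succession. Let $g_i(b)$ be the value for $V_b$ in the $i$th survey.

Effective degrees only decrease, so $g_1(b)\ge\dots\ge g_R(b)$. The $i$th survey settles at least $g_i(b)$ new nodes of $V_b$. Therefore
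$$g_R(b)\le|V_b|/R .$$
Put $\kappa_b=2g_R(b)+1$. For a level-$\ell$ segment $I$ in block $b$,
$$\mathrm{In}_I(x)\subseteq\{x\}\cup\bigl(K(x)\cap V_b\cap A\bigr),$$
which gives the first bound in (2). Also $\sum_b\kappa_b\le2\mu n/R+B$, which gives the second bound in (4).

### Finishing

After stage $\ell^*$, execute the blocks one at a time, in order. For a short block, use Lemma 9. For any other block, use a round robin if its step is open and a replay if it is recorded.

Every active node has now heard all nodes linked to it by the restricted plan. By (E) and (S), a final Sync settles every node. The root's broadcast in this Sync delivers all rumors to all nodes.

### Running time

By (1), (4) and the Cauchy–Schwarz inequality,
$$\sum_{b\text{ short}}w(b)\sqrt{\kappa_b/R}\ \le\ \frac LR\sqrt{\frac BR\sum_b\kappa_b}\ =\ O^*(R^5\cdot R^3)=O^*(R^8).$$
Also $R\sum_e\omega_e=O^*(R^8)$ and $LR^2=O^*(R^8)$. So at each level, the terms of (3) other than $n$ sum to $O^*(R^8)$ over all segments. The costs are as follows.

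| Operation | Rounds, up to $O^*$ |
|---|---|
| Root election and Phase I | $Rn$ |
| Part 1 of a stage | $n+R^8$ |
| Part 2 of a stage | $n+L\sqrt{R^4}$ |
| Part 3 of a stage | $R\,(n+L\sqrt R)$ |
| Finishing | $Bn+L+R^8$ |

Each entry is $O^*(R^8)$, and there are $O(\lambda)$ stages. The total is
$$O^*(R^8)=n^{8/7}\,2^{O(\sqrt{\log n})}.$$
This proves Theorem 1. ∎
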